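\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{problem}[thm]{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mc}[1]{\mathcal{#1}}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\arcsinh}{arcsinh}

\title{Frozen regions for the dimer model in three and higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Jockusch, Propp and Shor proved that a uniformly random domino tiling of a large Aztec diamond is frozen near its four corners. Simulations of Chandgotia, Sheffield and Wolfram suggest that tilings of the Aztec octahedron in $\Z^3$ freeze along its twelve edges. We prove this, together with its analog in every dimension $d\ge 3$. Along each of the $d\,2^{d-1}$ faces of codimension two there is a region of positive volume in which, with probability exponentially close to one, \emph{every} domino follows the brickwork pattern.

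The model has no height function and no known formula for its entropy. We work with a scalar potential dual to the limiting flow. It obeys a comparison principle, which lets us identify its blow-up at an edge. A Harnack-type inequality for monomers, valid on the lattice, then rules out individual defects.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Fix $d\geq 3$ and let $\Lambda=(\Z+\frac12)^d$. We identify each vertex of $\Lambda$ with the unit cube centered there. An edge is then a \emph{domino}, and a perfect matching is a \emph{tiling}. The \emph{Aztec octahedron} of order $n$ is
\[
A_n=\Big\{x\in\Lambda:\ \sum_{i=1}^d\big(|x_i|-\tfrac12\big)\le n-1\Big\}.
\]
For $d=2$ this formula gives the Aztec diamond, and for $d=3$ it gives the region simulated in \cite{CSW}. The rescaled sets $\frac1nA_n$ approximate $A=\{|x|_1\le1\}$. We call the faces of $A$ of codimension one \emph{facets}, and those of codimension two \emph{ridges}.

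A vertex $x$ is \emph{even} if $\sum_i(x_i-\frac12)\equiv n \pmod 2$, and \emph{odd} otherwise. The \emph{direction} of a domino is the unit vector from its even cube to its odd cube. A tiling whose dominoes all have the same direction is a \emph{brickwork}.

For each $i$ there is exactly one tiling $\tau^{(i)}$ of $A_n$ by dominoes parallel to $e_i$. It is a brickwork on each of the $2^{d-1}$ pieces cut out by the hyperplanes $x_j=0$, $j\ne i$. We show that near the ridges in the hyperplane $x_i=0$, almost every tiling of $A_n$ is equal to $\tau^{(i)}$.

\subsection{Two-dimensional background}

The arctic circle theorem \cite{JPS} says that a random tiling of the Aztec diamond consists of four brickwork regions surrounding a disordered disk. Its proofs rest on exact structure, such as domino shuffling or formulas for edge probabilities \cite{CEP}. For general planar regions there is a variational principle with an explicit entropy function \cite{CKP}, and monotone couplings of height functions help pass from the limit shape to the tiling itself.

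In three dimensions, Chandgotia, Sheffield and Wolfram \cite{CSW} proved a variational principle in which the height function is replaced by a divergence-free flow. Their entropy function is defined abstractly, so the theorem does not describe the limit shape. They asked whether the frozen regions in their simulations can be shown to exist, in three or more dimensions \cite[Problem 9.0.12]{CSW}.

\subsection{Main results and methods}

For $c\in(0,1)$ and $1\le i\le d$, let
\[
F_i(c)=\Big\{x\in A:\ 1-\sum_{j\ne i}|x_j|<c\,\min_{j\ne i}|x_j|\Big\}.
\]
This set is relatively open in $A$. It has $2^{d-1}$ components, and each contains the relative interior of one ridge.

\begin{thm}[Arctic theorem]\label{thm:main}
For every $d\ge3$ there is $c\in(0,1)$ with the following property. Let $K$ be a compact subset of $F_i(c)$, and let $\tau$ be a uniformly random tiling of $A_n$. Then there is $c'>0$ such that, for all large $n$,
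\[
\mathbb P\big(\tau\text{ contains every domino of }\tau^{(i)}\text{ that meets }nK\big)\ \ge\ 1-e^{-c'n}.
\]
\end{thm}

Say that an interior point of $A$ is \emph{frozen with direction $s$} if it has a neighborhood $U$ such that, with probability tending to one, all dominoes in $nU$ have direction $s$. A \emph{frozen region} is a connected component of the set of frozen points.

\begin{cor}\label{cor:count}
Each ridge of $A$ borders a frozen region, and different ridges give different regions. Hence there are at least $d\,2^{d-1}$ frozen regions, and at least twelve when $d=3$.
\end{cor}

Problem 9.0.12 of \cite{CSW} proposes one frozen region for each face of codimension two, and gives their number as $4\binom d2$. This agrees with $d\,2^{d-1}$ for $d=3$. For $d\ge4$ the corollary shows that there are more.

\begin{rem}
We do not locate the arctic surface, and we do not rule out further frozen regions. The constant $c$ comes from a compactness argument and is not explicit.
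\end{rem}

Relative to a brickwork, a tiling is a family of disjoint directed paths. We must show that none of them comes near the ridge. The proof has four steps.
\begin{enumerate}
\item The entropy-maximizing flow has a dual potential $\varphi$. Comparison with dilated copies of itself shows that $\varphi$ has a homogeneous blow-up at a ridge.
\item A homogeneous maximizing flow near a ridge contains no paths. Otherwise we could remove a thin layer of paths from the facet, reinsert it vertically, and gain entropy. This uses only concavity, symmetry and one strict inequality between two values of the entropy.
\item It follows that the blow-up of $\varphi$ is an explicit linear function. A barrier then shows that the flow is exactly the brickwork near the ridge.
\item This still allows $o(n^{d-1})$ stray paths, which large deviations at speed $n^d$ cannot see. Cutting a stray path creates two monomers. We show that the weight of such a pair changes slowly when the monomers are moved within suitable sets of positive density. The weight of one pair can therefore be bounded using the cost of inserting order $n^{d-1}$ paths, which the variational principle does see.
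\end{enumerate}

\subsection{Earlier work in higher dimensions}

The closest work is that of Kenyon and Wolfram \cite{KW}. They solve a large-$N$ limit of the dimer model in every dimension, show that its limit shapes have \emph{no} frozen regions, and record the existence of such regions for the ordinary model with $d>2$ as a conjecture. The dual potential used here is the analog of their limiting gauge function, and they suggest that it may be useful for the ordinary model. Arctic phenomena have also been studied numerically for rhombohedral tilings \cite{WMDB}, a different model which does have a height function.

Several of our tools adapt known ideas. The switching arguments go back to Heilmann and Lieb \cite{HL}, and reflection positivity for dimers is used in \cite{Taggi}. Lemma~\ref{lem:glue} is an elementary version of the capacity inequalities of \cite{Gur08,AO,SV}. Comparison with dilations and blow-up are standard in free boundary problems \cite{CS}.

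\subsection{Outline of paper}

Section~\ref{sec:prelim} collects facts about paths, entropy and monomers. Section~\ref{sec:potential} sets up the variational problem and its potential. Section~\ref{sec:macro} proves that the maximizing flow freezes, and Section~\ref{sec:micro} proves that the tiling does. We do not assume a large deviation principle; the bounds we need are proved along the way. Section~\ref{sec:open} lists open problems.

\section{Preliminaries}\label{sec:prelim}

By symmetry we may take $i=d$. We write $x=(y,t)$ with $y\in\R^{d-1}$, and call $t$ the \emph{height}. The reflection $\theta(y,t)=(y,-t)$ preserves $A_n$ and exchanges even and odd vertices. We put $k=d-1$.

\subsection{Defect paths}

Let $\tau_0$ be the brickwork with direction $e_d$, and call its dominoes \emph{bricks}. A brick is located at its center, so its height is an integer. Where all coordinates of $y$ are positive, $\tau_0$ agrees with $\tau^{(d)}$. There a brick lies in $A_n$ exactly when $|y|_1+|t|\le n-1+k/2$.

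Given a tiling, draw an arrow from a brick $D$ to a brick $D'\neq D$ if the even cube of $D$ is matched to the odd cube of $D'$. The arrows form disjoint downward paths, which we call \emph{defect paths}. Their steps are $(\pm e_j,-1)$ for $j<d$, and $(0,-2)$. The bricks that they miss are exactly those belonging to the tiling. Let
\[
a_*=\arcsinh k,\qquad\text{so that}\qquad 2k\,e^{-a_*}+e^{-2a_*}=1 .
\]
Giving a step that drops by $j$ the probability $e^{-a_*j}$ defines a random walk with centered horizontal steps. We call it the \emph{free walk}.

\subsection{Entropy}

Let $\mu$ be a measure on tilings of $\Lambda$ that is invariant under even translations. Its \emph{mean current} is the expected direction of the domino at an even vertex, and lies in $\mc O=\{|v|_1\le1\}$. Let $h(\mu)$ be its specific entropy \emph{per even vertex}. Let $\ent(v)$ be the maximum of $h$ over measures of mean current $v$. For $d=3$ this is twice the function in \cite{CSW}.

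We use the following standard facts \cite[Chapter 15]{Georgii}. The function $\ent$ is bounded, nonnegative, concave, upper semicontinuous and invariant under signed permutations. For a cube $Q$ of even side, the Shannon entropy satisfies $H(\mu|_Q)\ge\frac12|Q|\,h(\mu)$. Finally, suppose random tilings of growing cubes or tori $Q$ have average mean current tending to $v$. Averaging over translations gives
\begin{equation}\label{eq:standard}
\limsup\ 2H/|Q|\le \ent(v).
\end{equation}

It is convenient to measure currents relative to $\tau_0$. Set
\[
E(u)=\ent(e_d-u)\quad\text{on}\quad \mc U=\Big\{u:\ \sum_{j<d}|u_j|\le\min(u_d,\,2-u_d)\Big\}.
\]
Here $u$ is the upward flux of defect paths, and $E(0)=0$. We abbreviate
\[
E(\rho,w)=E(-w/k,\dots,-w/k,\rho).
\]
This function is concave, and it is even in $w$.

\begin{lemma}\label{lem:ent}
\begin{enumerate}
\item[(a)] If $a\in\R^d$ and $a_d\ge\arcsinh\sum_{j<d}\cosh a_j$, then $E(u)\le a\cdot u$ on $\mc U$.
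\item[(b)] $E(\rho e_d)/\rho\to a_*$ as $\rho\downarrow0$.
\item[(c)] If $0<\rho\le1$ and $|w|<\rho$, then $E(\rho,w)>E(\rho,\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Give a domino of direction $s$ the weight $e^{a\cdot(s-e_d)}$. By hypothesis, the weights of the $2d-1$ possible steps of a defect path sum to at most one. A tiling of a cube $Q$ is determined by data along $\partial Q$ and by the paths entering $Q$. So the total weight of all tilings of $Q$ is at most $e^{o(|Q|)}$. Jensen's inequality gives $h(\mu)-a\cdot u\le0$ when $\mu$ has mean current $e_d-u$.

For (b) and (c) we use the Bethe approximation. For a nonnegative $N\times N$ matrix $W$, let $\mc B(W)$ be the maximum, over doubly stochastic matrices $P$, of
\[
\sum_{i,j}\big[P_{ij}\log(W_{ij}/P_{ij})+(1-P_{ij})\log(1-P_{ij})\big].
\]
Then $\mc B(W)\le\log\per W\le\mc B(W)+\frac N2\log2$. The lower bound is due to Schrijver and Gurvits \cite{Sch,Gur11}, and the upper bound to Anari and Rezaei \cite{AR}. For a probability vector $p$ on the $2d$ directions, put
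\[
b(p)=\sum_s\big[-p_s\log p_s+(1-p_s)\log(1-p_s)\big],\qquad \beta(v)=\max\Big\{b(p):\sum_s p_s\,s=v\Big\}.
\]
The function $b$ is concave on the simplex \cite{Von}, so $\beta$ is concave.

Use the edge weights $e^{a\cdot s}$. Apply the lower bound on a torus, together with \eqref{eq:standard}. Apply the upper bound in a cube, after conditioning on the dominoes that cross its boundary. We obtain, for every $a$,
\[
0\le \max_v\big(\ent(v)+a\cdot v\big)-\max_v\big(\beta(v)+a\cdot v\big)\le\tfrac12\log2 .
\]
Legendre duality then gives
\begin{equation}\label{eq:bethe}
\beta\le\ent\le\beta+\tfrac12\log2 .
\end{equation}

(b) The upper bound is (a). For the lower bound, take $p_{e_d}=1-\epsilon$ and distribute the remaining mass according to a step of the free walk. If $\bar\jmath$ is the mean drop of a step, then $\rho=\epsilon\bar\jmath$ and $b(p)=\epsilon a_*\bar\jmath+O(\epsilon^2)$.

(c) By concavity and evenness it suffices to treat $w=0$. Put $q=\rho/k\le\frac12$. The only $p$ corresponding to $(\rho,\rho)$ gives mass $1-\rho$ to $e_d$ and mass $q$ to each $e_j$, $j<d$. Splitting each mass $q$ equally between $\pm e_j$ gives a vector corresponding to $(\rho,0)$. The values of $b$ at these two vectors are
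\begin{align*}
b_1&=\rho\log k-(1-\rho)\log(1-\rho)+k(1-q)\log(1-q),\\
b_0&=\rho\log 2k-(1-\rho)\log(1-\rho)+2k(1-\tfrac q2)\log(1-\tfrac q2).
\end{align*}
Suppose $\rho\le\frac34$. The last term of $b_0$ is at least $-\rho$, and
\[
-(1-\rho)\log(1-\rho)\ge\tfrac{\rho}{3}\log4>\rho(1-\log2).
\]
So $b_0>\rho\log k$. On the other hand, (a) with $a_1=\dots=a_k\to\infty$ gives $E(\rho,\rho)\le\rho\log k$.

Suppose $\rho\ge\frac34$. Expanding in $q$,
\[
b_0-b_1=\rho\Big(\log2-\sum_{j\ge2}\frac{(1-2^{1-j})\,q^{j-1}}{j(j-1)}\Big).
\]
The sum is largest at $q=\frac12$, where it equals $3\log\frac43-\log2<0.17$. Hence $b_0-b_1>0.39>\frac12\log2$, and \eqref{eq:bethe} finishes the proof.
\end{proof}

\subsection{Monomers}

Let $Z(S)$ be the number of tilings of $A_n\setminus S$, and let $Z=Z(\emptyset)$. The points of $S$ are called \emph{monomers}.

\begin{lemma}\label{lem:switch}
Let $x\neq x'$ be even and let $v\ne v'$ be odd.
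\begin{enumerate}
\item[(a)] If $x\in S$, then $Z(S)\,Z\le\sum_{v\in S\text{ odd}}Z(x,v)\,Z(S\setminus\{x,v\})$.
\item[(b)] $Z(x,v)\,Z(x',v')\le Z\cdot Z(x,v,x',v')+Z(x,v')\,Z(x',v)$.
\item[(c)] If $x$ has positive height and $v$ has negative height, then $Z(x,v)^2\le Z(x,\theta x)\,Z(\theta v,v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) and (b), superimpose two tilings counted by the left side. In (a) the alternating path from $x$ ends at an odd point of $S$. In (b) the path from $x'$ ends at $v'$ or at $x$. Exchanging the two tilings along this path is an injection into the pairs counted by the right side.

For (c), sum over the set $T$ of dominoes crossing the hyperplane $t=0$. This gives $Z(x,v)=\sum_TZ^+(T,x)\,Z^+(T,\theta v)$, where $Z^+$ counts tilings of the upper half. Now apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Gluing}

Let $G$ be a finite bipartite graph with vertex weights $\lambda_x\ge0$. Let $Z_G(\lambda)$ be the sum, over all matchings, of the product of $\lambda_x$ over uncovered vertices. Partition the vertices into \emph{blocks}, and call an edge between two different blocks a \emph{link}.

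A \emph{local configuration} on a block $B$ is a set of edges meeting $B$ that covers each vertex of $B$ at most once. Its weight is the product of $\lambda_x$ over the uncovered $x\in B$. Laws $\nu_B$ on local configurations are \emph{compatible} if each link has the same probability under the laws of its two blocks.

\begin{lemma}\label{lem:glue}
If there are $L$ links and the laws $\nu_B$ are compatible, then
\[
\log Z_G(\lambda)\ \ge\ \sum_B\big(H(\nu_B)+\mathbb E_{\nu_B}\log\mathrm{weight}\big)-L\log2 .
\]
\end{lemma}

\begin{proof}
First, for any weighted bipartite graph and any $x,v$ of opposite parity,
\begin{equation}\label{eq:rayleigh}
Z_{G-x}\,Z_{G-v}\le Z_G\,Z_{G-x-v}.
\end{equation}
Indeed, superimpose matchings of $G-x$ and $G-v$. By parity the alternating path from $x$ misses $v$. Exchanging along it is a weight-preserving injection.

Now delete all links. For each link $e=xv$, add $z_e>0$ to $\lambda_x$ and $1/z_e$ to $\lambda_v$. Restore the links one at a time, removing these extra weights as we go. Just before $e$ is restored, the partition function has the form
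\[
\alpha_0+\alpha_xz_e+\alpha_v/z_e+\alpha_{xv},
\]
and just afterwards it is $\alpha_0+\alpha_{xv}$. By \eqref{eq:rayleigh}, $\alpha_x\alpha_v\le\alpha_0\alpha_{xv}$. So the infimum of the first expression over $z_e$ is at most twice the second.

Hence $Z_G(\lambda)\ge2^{-L}\inf_zF(z)$, where $F$ is the partition function with all links deleted. The function $F$ is a product over blocks of sums over local configurations. Apply Jensen's inequality to each factor, using $\nu_B$. The terms involving $\log z_e$ cancel by compatibility.
\end{proof}

\section{Flows and potentials}\label{sec:potential}

\subsection{The variational problem}

Let $\Sigma=\{x:\ x_i>0,\ \sum x_i<1\}$. Its boundary consists of a facet of $A$ and of $d$ coordinate faces. Let $\mc H$ be the space of functions in $H^1(\Sigma)$ that vanish on the coordinate faces. A \emph{flow} is a measurable $u:\Sigma\to\mc U$ such that
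\[
\int_\Sigma u\cdot\nabla\psi=0\qquad\text{for all }\psi\in\mc H.
\]
Thus $u$ is divergence-free and has no flux through the facet. Let $M$ be the supremum of $\int_\Sigma E(u)$ over flows. Since $E$ is concave and upper semicontinuous, this integral is upper semicontinuous under weak$^*$ convergence.

\begin{prop}\label{prop:upper}
$\log Z\le2^{d-1}n^d\,(M+o(1))$.
\end{prop}

\begin{proof}
On each rescaled brick in the positive orthant, let $u_n$ be $e_d$ minus the expected direction of the domino covering its even cube. Let $u$ be a subsequential weak$^*$ limit.

Let $\psi$ be smooth and vanish near the coordinate faces. Sum the increment of $\psi(\cdot/n)$, from even cube to odd cube, over the dominoes in the orthant. The result is the same for every tiling, including $\tau^{(d)}$. It follows that $u$ is a flow.

By symmetry, $\log Z$ is at most $2^d$ times the entropy of the tiling in the orthant. Cut $\Sigma$ into cubes of side $\delta$ and use subadditivity and \eqref{eq:standard}. Along the subsequence this gives
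\[
\limsup\ 2^{1-d}n^{-d}\log Z\le\int E(u^\delta)+O(\delta),
\]
where $u^\delta$ is the average of $u$ on each cube. As $\delta\to0$, $u^\delta\to u$ almost everywhere. Upper semicontinuity of $E$ and Fatou's lemma finish the proof.
\end{proof}

\subsection{The potential}

Define
\[
\Phi(a)=\max_{u\in\mc U}\big(E(u)-a\cdot u\big),\qquad J(\psi)=\int_\Sigma\Phi(\nabla\psi).
\]
The function $\Phi$ is convex, Lipschitz and nonnegative, and $\Phi(a_*e_d)=0$ by Lemma~\ref{lem:ent}(a). Also $\Phi(a)+a_d$ is even in $a$, so $\Phi(a)\ge\Phi(0)-a_d$.

For a flow $u$ and $\psi\in\mc H$, the \emph{gap}
\[
\Gamma[\psi]=\Phi(\nabla\psi)+u\cdot\nabla\psi-E(u)
\]
is nonnegative, and its integral is $J(\psi)-\int E(u)$.

\begin{prop}\label{prop:potential}
There are a flow $u$ with $\int E(u)=M$, and functions $\varphi_\epsilon\in\mc H$ indexed by a sequence $\epsilon\to0$, such that:
\begin{enumerate}
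\item[(a)] $\int\Gamma[\varphi_\epsilon]\to0$;
\item[(b)] $0\le\varphi_\epsilon\le a_*t$;
\item[(c)] for each $z$ in the closed facet and each $r\in(0,1)$, we have $\varphi_\epsilon(z+r(x-z))\ge r\varphi_\epsilon(x)$ for almost every $x$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\varphi_\epsilon$ be the unique minimizer in $\mc H$ of $J_\epsilon(\psi)=J(\psi)+\frac\epsilon2\int|\nabla\psi|^2$. The Euler--Lagrange condition provides a measurable $u_\epsilon:\Sigma\to\mc U$ with
\[
\Phi(\nabla\varphi_\epsilon)=E(u_\epsilon)-u_\epsilon\cdot\nabla\varphi_\epsilon,\qquad \int(u_\epsilon-\epsilon\nabla\varphi_\epsilon)\cdot\nabla\psi=0\quad(\psi\in\mc H).
\]
Since $J_\epsilon(\varphi_\epsilon)\le J(0)$, we have $\epsilon\nabla\varphi_\epsilon\to0$ in $L^2$. So a subsequential weak$^*$ limit $u$ of $u_\epsilon$ is a flow. Taking $\psi=\varphi_\epsilon$ gives $J(\varphi_\epsilon)\le\int E(u_\epsilon)$. Therefore
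\[
M\le\liminf J(\varphi_\epsilon)\le\limsup J(\varphi_\epsilon)\le\int E(u)\le M,
\]
which proves (a).

For (b), note that $\int\partial_tg\ge0$ for nonnegative $g\in\mc H$. Together with $\Phi(a)\ge\Phi(0)-a_d$, this shows that replacing $\varphi_\epsilon$ by its positive part does not increase $J_\epsilon$. Next let $g=(\varphi_\epsilon-a_*t)_+$. On $\{g>0\}$ we have
\[
\Phi(\nabla\varphi_\epsilon)\ge\Phi(a_*e_d),\qquad |\nabla\varphi_\epsilon|^2\ge a_*^2+2a_*\partial_tg.
\]
So replacing $\varphi_\epsilon$ by $\min(\varphi_\epsilon,a_*t)$ does not increase $J_\epsilon$ either. Uniqueness gives (b).

For (c), let $\Sigma'=z+r(\Sigma-z)\subset\Sigma$, and define $\varphi'$ on $\Sigma'$ by $\varphi'(z+r(x-z))=r\varphi_\epsilon(x)$. By scaling, $\varphi'$ minimizes the same functional on $\Sigma'$, among functions vanishing on the faces of $\Sigma'$ not contained in the facet. Since $\varphi_\epsilon\ge0$, the function $\min(\varphi_\epsilon,\varphi')$ is a competitor on $\Sigma'$. The function $\max(\varphi_\epsilon,\varphi')$, extended by $\varphi_\epsilon$, is a competitor on $\Sigma$. The two competitors have the same total energy as the two minimizers. By uniqueness, $\varphi'\le\varphi_\epsilon$.
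\end{proof}

From now on $u$ denotes this maximizer. After passing to a subsequence, $\varphi_\epsilon$ has a weak$^*$ limit $\varphi$, which we call the \emph{potential}. It also satisfies (b) and (c).

Let $\chi\ge0$ be Lipschitz. Let $u'$ be any $\mc U$-valued field with $\int u'\cdot\nabla(\chi\psi)=0$ for all $\psi\in\mc H$. Pointwise,
\[
E(u')-u'\cdot\nabla\varphi_\epsilon\le\Phi(\nabla\varphi_\epsilon)=E(u)-u\cdot\nabla\varphi_\epsilon+\Gamma[\varphi_\epsilon].
\]
Multiply by $\chi$, integrate by parts and let $\epsilon\to0$ to get
\begin{equation}\label{eq:cal}
\int\big(\chi E(u')+\varphi\,u'\cdot\nabla\chi\big)\ \le\ \int\big(\chi E(u)+\varphi\,u\cdot\nabla\chi\big).
\end{equation}
When \eqref{eq:cal} holds for all such $\chi$ and $u'$, we say that $\varphi$ \emph{calibrates} $u$. No derivative of $\varphi$ appears in this condition, so it behaves well under limits.

\subsection{Contact and freezing}

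For $V\subset\R^{d-1}$, let $\col(V)=\{(y,t)\in\Sigma:\ y\in V\}$. The next two lemmas say that $u$ vanishes on the columns where $\varphi$ touches its upper bound, and conversely.

\begin{lemma}\label{lem:contact}
If $V$ is open and $u=0$ on $\col(V)$, then $\varphi=a_*t$ on $\col(V)$.
\end{lemma}

\begin{proof}
Take $\chi=\chi_1(y)\,(t_0-t)_+$, where $\chi_1\ge0$ is supported in $V$ and the support of $\chi$ avoids the facet. The constant field $u'=\rho e_d$ is allowed in \eqref{eq:cal}. Divide by $\rho$ and let $\rho\to0$. Lemma~\ref{lem:ent}(b) gives
\[
\int\chi_1(y)\int_0^{t_0}(a_*t-\varphi)\,dt\,dy\le0.
\]
The integrand is nonnegative, so it vanishes.
\end{proof}

\begin{lemma}[Barrier]\label{lem:barrier}
For each $C_0$ there is $\eta>0$ with the following property. Let $V=B(y_0,2T)$ be a ball in $(0,\infty)^{d-1}$ such that $\col(V)$ has height at most $C_0T$. If
\[
\int_{\col(V)}(a_*t-\varphi)\le\eta\,T^{d+1},
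\]
then $u=0$ on $\col(B(y_0,T/2))$.
\end{lemma}

\begin{proof}
We first improve $\varphi_\epsilon$ so that it has a pointwise lower bound. Extend $\varphi_\epsilon$ by zero outside the positive orthant. For $\zeta\in[0,\infty)^d$, write $\varphi^\zeta=\varphi_\epsilon(\cdot-\zeta)$ and $u^\zeta=u(\cdot-\zeta)$, and let $g=(\varphi^\zeta-\varphi_\epsilon)_+$. On $\{g>0\}$,
\[
\Phi(\nabla\varphi^\zeta)=E(u^\zeta)-u^\zeta\cdot\nabla\varphi^\zeta+\Gamma[\varphi_\epsilon](\cdot-\zeta),\qquad \Phi(\nabla\varphi_\epsilon)\ge E(u^\zeta)-u^\zeta\cdot\nabla\varphi_\epsilon .
\]
Hence
\[
J(\max(\varphi_\epsilon,\varphi^\zeta))-J(\varphi_\epsilon)\le\int\Gamma[\varphi_\epsilon]-\int_\Sigma u^\zeta\cdot\nabla g.
\]
The last integral is nonnegative. To see this, test $u^\zeta$ against $g\,f(\sum x_i)$, where $f$ decreases from $1$ to $0$ just below $1$, and use that $\sum_iu_i\ge0$ on $\mc U$.

Let $\hat\varphi_\epsilon$ be the average of $\max(\varphi_\epsilon,\varphi^\zeta)$ over $\zeta\in[0,\sigma T]^d$, where $\sigma<1/d$ is chosen below. By convexity of $J$,
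\[
\int\Gamma[\hat\varphi_\epsilon]\le2\int\Gamma[\varphi_\epsilon]\to0.
\]
Also $0\le\hat\varphi_\epsilon\le a_*t$. The averages of $\varphi^\zeta$ converge uniformly as $\epsilon\to0$. So on $\col(B(y_0,T))$,
\begin{equation}\label{eq:lowerhat}
\hat\varphi_\epsilon\ge a_*t-a_*\sigma T-\eta\sigma^{-d}T-o(1).
\end{equation}

Now consider the barrier
\[
\psi(y,t)=(a_*+C_1\kappa^2)\,t-\kappa\,(2|y-y_0|-T)_+ .
\]
Its horizontal gradient has size at most $2\kappa$. By Lemma~\ref{lem:ent}(a), we can choose $C_1=C_1(d)\geq 1$ so that, for all $\kappa\le\frac12$,
\[
u\cdot\nabla\psi\ge E(u)+\kappa^2u_d .
\]
Choose $\kappa$ so small that $\psi\le a_*t-\kappa T/2$ where $|y-y_0|=T$. Then choose $\sigma$ and $\eta$ so that the right side of \eqref{eq:lowerhat} exceeds $a_*t-\kappa T/4$ for small $\epsilon$.

The function $g=(\psi-\hat\varphi_\epsilon)_+$ on $\col(B(y_0,T))$, extended by zero, now belongs to $\mc H$. Since $\Phi\ge0$, we have $u\cdot\nabla\hat\varphi_\epsilon\le E(u)+\Gamma[\hat\varphi_\epsilon]$. Thus
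\[
0=\int u\cdot\nabla g\ge\kappa^2\int_{\{g>0\}}u_d-\int\Gamma[\hat\varphi_\epsilon].
\]
The set $\{g>0\}$ contains $\col(B(y_0,T/2))$. Letting $\epsilon\to0$ gives $u_d=0$ there, and so $u=0$.
\end{proof}

\section{Freezing of the maximizing flow}\label{sec:macro}

\subsection{Statement and blow-up}

\begin{thm}\label{thm:macro}
There is $c_0\in(0,1)$ such that $u=0$ on $\col(\Omega)$, where
\[
\Omega=\Big\{y\in(0,\infty)^{d-1}:\ 1-\sum_jy_j<c_0\min_jy_j\Big\}.
\]
\end{thm}

Let $z_0=(\frac1k,\dots,\frac1k,0)$ be the center of a ridge. Define
\[
\varphi_r(x)=\varphi(z_0+rx)/r,\qquad u_r(x)=u(z_0+rx).
\]
As $r\downarrow0$, their domains increase to the wedge
\[
W=\{0<t<\xi\},\qquad \xi=-\sum_jy_j.
\]
We define flows and calibrations on $W$ as on $\Sigma$. The test functions now vanish on $\{t=0\}$, and the cutoffs and the test functions for flows have bounded support.

By Proposition~\ref{prop:potential}(c), $\varphi_r$ increases as $r$ decreases. By (b) it converges in $L^1_{\rm loc}$ to a function $\varphi_0\le a_*t$, which is necessarily homogeneous of degree one.

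Let $z$ be parallel to the ridge. Apply (c) at the point $z_0+rz$, with ratio $\frac12$, and let $r\to0$. This gives
\[
\varphi_0\big(\tfrac12x+\tfrac12z\big)\ge\tfrac12\varphi_0(x)=\varphi_0\big(\tfrac12x\big).
\]
The same holds for $-z$. Hence $\varphi_0$ depends only on $(\xi,t)$.

Let $\mc K$ be the set of flows on $W$ calibrated by $\varphi_0$. The right side of \eqref{eq:cal} is concave and weak$^*$ upper semicontinuous in $u$. So $\mc K$ is convex and compact, and it contains every weak$^*$ limit of $u_r$. It is preserved by dilations, by translations along the ridge, and by permutations of the first $k$ coordinates. These maps generate a virtually solvable group, which is therefore amenable. By Day's fixed point theorem \cite{Day}, some $\bar u\in\mc K$ is invariant under all of them.

\subsection{Homogeneous flows are frozen}

\begin{prop}\label{prop:homog}
The invariant flow $\bar u$ is zero.
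\end{prop}

\begin{proof}
Write $\bar u=(-w/k,\dots,-w/k,\rho)$, where $\rho$ and $w$ depend only on $t/\xi$. The flow condition gives a Lipschitz stream function $\Psi(\xi,t)$ with
\[
\partial_\xi\Psi=\rho,\qquad\partial_t\Psi=-w,\qquad\Psi(t,t)=0 .
\]
It is homogeneous of degree one. The constraint $\bar u\in\mc U$ reads $|w|\le\rho\le2-|w|$.

Let $\Psi'$ be another Lipschitz function that obeys this constraint, vanishes on $\{\xi=t\}$, and equals $\Psi$ for $\xi\ge1$. It defines a flow $u'$ on $W$. Use \eqref{eq:cal} with $\chi$ a product of two cutoffs: one in $\xi$ that equals $1$ on $[0,2]$, and one in the directions along the ridge. Then $(u'-\bar u)\cdot\nabla\chi=0$, and we obtain
\begin{equation}\label{eq:localmax}
\iint_{0<t<\xi<1}E(\rho',w')\le\iint_{0<t<\xi<1}E(\rho,w).
\end{equation}

\emph{Step 1: the density is largest at the facet.} Let $s=\xi-t$ be the depth below the facet, and put $g(s,t)=\Psi(s+t,t)$. Then $\partial_sg=\rho$ and $0\le\partial_tg=\rho-w\le2\rho$. So $g(s,t)/s=g(1,t/s)$ increases to a limit $\rho_0\le2$ as $t/s\to\infty$. Euler's relation $g=s\,\partial_sg+t\,\partial_tg$ gives
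\begin{equation}\label{eq:rho0}
|w|\le\rho\le g/s\le\rho_0 .
\end{equation}
Suppose for contradiction that $\rho_0>0$. Since $g(s+2t,0)\ge g(s,t)$, we have $g(1,0)>0$. Thus $g(s,t)\ge g(1,0)\,s$ everywhere.

\emph{Step 2: the entropy of a thin layer.} Let $R_\delta=\{\xi<1,\ \Psi\le\rho_0\delta\}$. This set lies in $\{s\le C\delta\}$. At each height $t\in(0,1)$ its width is $\delta(1+o(1))$. Therefore
\[
|R_\delta|=\delta+o(\delta),\qquad\iint_{R_\delta}\rho=\rho_0\delta+o(\delta),\qquad\iint_{R_\delta}(\rho-w)\le\int_0^{C\delta}g(s,1)\,ds=O(\delta^2).
\]
The average of $(\rho,w)$ over $R_\delta$ thus tends to $(\rho_0,\rho_0)$. In particular $\rho_0\le1$. By Jensen's inequality and upper semicontinuity,
\begin{equation}\label{eq:layer}
\iint_{R_\delta}E(\rho,w)\le\delta\,E(\rho_0,\rho_0)+o(\delta).
\end{equation}

\emph{Step 3: moving the layer.} We remove this layer, slide the rest of the flow toward the facet, and put the removed flux in a vertical strip. Precisely, let
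\[
\Psi'(\xi,t)=\begin{cases}\big(\Psi(\xi+\delta,t)-\rho_0\delta\big)_+&\xi\le1-\delta,\\[2pt] \big(\Psi(1,t)-\rho_0(1-\xi)\big)_+&1-\delta\le\xi\le1.\end{cases}
\]
This function is continuous and equals $\Psi$ at $\xi=1$. By \eqref{eq:rho0} it vanishes on $\{\xi=t\}$. Where it is positive in the strip, $(\rho',w')=(\rho_0,w(1,t))$, which is allowed because $|w|\le\rho_0\le1$.

Relative to $\Psi$, we lose the entropy of $R_\delta$ and gain $\delta\int_0^1E(\rho_0,w(1,t))\,dt+o(\delta)$. So \eqref{eq:localmax} and \eqref{eq:layer} give
\[
\int_0^1E(\rho_0,w(1,t))\,dt\le E(\rho_0,\rho_0).
\]
By Lemma~\ref{lem:ent}(c), $|w|=\rho_0$ almost everywhere. Then \eqref{eq:rho0} forces $\rho=\rho_0$, so $\Psi=\rho_0(\xi-t)$.

\emph{Step 4: rounding the corner.} For small $\epsilon>0$, let $f(\xi)=\epsilon\min(\xi,1-\xi)_+$ and
\[
\Psi'=\rho_0\big(\xi-\max(t,f(\xi))\big).
\]
On $\{t<f(\xi)\}$ this replaces $(\rho_0,\rho_0)$ by $(\rho_0(1\pm\epsilon),0)$. Elsewhere it changes nothing. The concave function $E(\cdot,0)$ is continuous on $(0,2)$, so by Lemma~\ref{lem:ent}(c) the entropy strictly increases. This contradicts \eqref{eq:localmax}.
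\end{proof}

\subsection{Proof of Theorem~\ref{thm:macro}}

By Proposition~\ref{prop:homog}, $\varphi_0$ calibrates the zero flow. The proof of Lemma~\ref{lem:contact} applies on $W$ and gives $\varphi_0=a_*t$.

Write $z_0=(y_0,0)$. Since $\varphi_r\to\varphi_0$ in $L^1_{\rm loc}$, the integral of $a_*t-\varphi$ over $\col(B(y_0,2T))$ is $o(T^{d+1})$ as $T\to0$. Lemma~\ref{lem:barrier} shows that $u=0$ on $\col(V_0)$ for some ball $V_0$ around $y_0$. By Lemma~\ref{lem:contact}, $\varphi=a_*t$ there.

Choose $c_0$ so that $q=(1-c_0)y_0\in V_0$. Let $y\in\Omega$ with $\sum y_j<1$, and put $r=(1-\sum y_j)/c_0<\min y_j$. Then $z=(y-rq)/(1-r)$ has nonnegative coordinates summing to one. The dilation with center $(z,0)$ and ratio $r$ maps $\col(V_0)$ onto the columns over a neighborhood of $y$. Proposition~\ref{prop:potential}(b) and (c) give $\varphi=a_*t$ on these columns.

So $\varphi=a_*t$ on $\col(\Omega)$. Applying Lemma~\ref{lem:barrier} to small balls in $\Omega$ completes the proof. \qed

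\section{Freezing of the tiling}\label{sec:micro}

We say that a vertex or brick $(y,t)$ lies \emph{over} a set $K\subset\R^{d-1}$ if $y\in nK$. The main step in this section is Proposition~\ref{prop:pair}, which bounds the weight of two monomers over $\Omega$.

\subsection{The lower bound}

Partition $A_n$ into blocks using the cubes of the grid $\ell\Z^d$, with $\ell$ even. Let $L$ be the number of links.

\begin{prop}\label{prop:lower}
Let $K\subset\Omega$ be compact and let $\eta>0$. There is $\ell$ such that, for all large $n$, there are compatible laws $\nu_B$ on local configurations with no uncovered vertices, satisfying:
\begin{enumerate}
\item[(a)] if $B$ contains a vertex over $K$, then $\nu_B$ gives probability at least $1-\eta$ to the restriction of $\tau_0$;
\item[(b)] $\sum H(\nu_B)-L\log2\ge\log Z-\eta n^d$, where the sum is over the remaining blocks.
\end{enumerate}
\end{prop}

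\begin{proof}
We construct the laws in the positive orthant and extend them by the coordinate reflections. Compatibility across the coordinate hyperplanes is then automatic.

\emph{Smoothing.} Extend $u$ by zero to the whole orthant, where it remains divergence-free. Choose measurably an invariant measure $\mu_x$ with mean current $e_d-u(x)$ and entropy $E(u(x))$. Where $u(x)=0$, this is the point mass at $\tau_0$. Let $\omega$ be a smooth probability density supported in $[\delta,2\delta]^d$, and put
\[
\bar\mu_x=\int\mu_{x+\zeta}\,\omega(\zeta)\,d\zeta .
\]
Let $p_s(x)$ be the probability of direction $s$ under $\bar\mu_x$. These functions are smooth near the closed orthant, and $\sum_sp_s\,s$ is divergence-free.

The measure $\bar\mu_x$ is the point mass at $\tau_0$ when $\sum x_i>1-d\delta$. By Theorem~\ref{thm:macro}, if $\delta$ is small, the same is true when $y$ is in a neighborhood of $K$.

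\emph{Discretization.} Let $e=\{x,x+e_i\}$ be an edge meeting the orthant, and consider the square face dual to $e$, rescaled by $1/n$. Let $P_e$ be the average of $p_{e_i}+p_{-e_i}$ over the corners of that face. Let $Q_e$ be the average of $p_{e_i}-p_{-e_i}$ over the whole face. Set
\[
\pi(e)=\tfrac12(P_e\pm Q_e),
\]
with the plus sign when $x$ is even. Around any vertex, the terms $\frac12P_e$ sum to one, and the other terms cancel by the divergence theorem. So $\pi$ sums to one at every vertex. Also $\pi(e)=p_s(x/n)+O(1/n)$, where $s$ is the direction of $e$.

To absorb this error we use a second edge function $\pi^0$. Let $m(x)=n-1-\sum_i(x_i-\frac12)$, and let $\bar x$ be the mean of the coordinates of $x$. For a small constant $\gamma=\gamma(d)>0$, put
\[
\pi^0(\{x,x+e_i\})=\begin{cases}\dfrac{\gamma\, m(x)}n&x\text{ odd},\\[8pt] \dfrac1d-\dfrac{\gamma\,(m(x)+1)}n-\dfrac{2d\gamma}{d-1}\cdot\dfrac{x_i-\bar x}n&x\text{ even}.\end{cases}
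\]
Direct substitution shows that $\pi^0$ sums to one at every vertex. It is nonnegative. It vanishes on edges leaving $A_n$, because the vertices with $m=0$ are odd. It is bounded below by a positive constant where $m\ge\delta n/2$.

\emph{The block laws.} Fix a small $\epsilon>0$. For each block $B$ pick a point $x_B\in\frac1nB$, and let $p^B(e)$ be the probability of $e$ under $\bar\mu_{x_B}$. On the edges meeting $B$, consider
\[
(1-\epsilon)\pi+\epsilon\pi^0-(1-2\epsilon)p^B=\epsilon\pi^0+\epsilon p^B+(1-\epsilon)(\pi-p^B).
\]
The difference $\pi-p^B$ is $O(\ell/n)$, and it vanishes on blocks that meet $\{m<\delta n\}$. So for large $n$ the displayed function is nonnegative. It sums to $2\epsilon$ at each vertex of $B$ and vanishes on edges leaving $A_n$. By integrality of the bipartite matching polytope, it is $2\epsilon$ times the edge probabilities of a law $\nu_B'$ on local configurations covering $B$. Put
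\[
\nu_B=(1-2\epsilon)\,\bar\mu_{x_B}|_B+2\epsilon\,\nu_B' .
\]
Its edge probabilities are $(1-\epsilon)\pi+\epsilon\pi^0$, so these laws are compatible. Property (a) holds if $2\epsilon\le\eta$.

For a full cube $B$, concavity of Shannon entropy gives
\[
H(\nu_B)\ge(1-2\epsilon)\,\frac{|B|}2\int E(u(x_B+\zeta))\,\omega(\zeta)\,d\zeta .
\]
The right side is zero for the blocks in (a). Summing over the other blocks in all orthants gives at least
\[
2^{d-1}n^d\big(M-O(\epsilon+\delta)-o(1)\big).
\]
Since $L=O(n^d/\ell)$, Proposition~\ref{prop:upper} yields (b) for suitable $\epsilon$, $\delta$ and $\ell$.
\end{proof}

\subsection{Moving a monomer}

The following lemma plays the role of a weak Harnack inequality. It uses nothing about the limit shape.

\begin{lemma}\label{lem:harnack}
Let $x\in A_n$ be even, with all coordinates larger than $2j+2$. There is a set $X$ of even vertices of $A_n$, within $\ell^1$ distance $2j$ of $x$, such that $|X|\ge c(d)j^d$ and
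\[
Z(x_1,\theta x_2)\ge(8d)^{-2j}\,Z(x,\theta x)\qquad\text{for all }x_1,x_2\in X.
\]
\end{lemma}

\begin{proof}
Let $p(e)$ be the probability of the edge $e$ in a uniform tiling of $A_n$. Suppose the distinct even vertices $x_1,x_1'$ are both adjacent to $v'$, and let $v\neq v'$ be odd. Adding the domino $x_1v'$ shows that $Z(x_1,v,x_1',v')\le Z(x_1',v)$ and $Z(x_1,v')\le Z$. So Lemma~\ref{lem:switch}(b) gives
\begin{equation}\label{eq:move}
Z(x_1',v)\ge\tfrac12\,p(x_1'v')\,Z(x_1,v).
\end{equation}

Let $X_0=\{x\}$. Given $X_i$, let $N_i$ be its set of neighbors. Form $X_{i+1}$ by adding every vertex joined to $N_i$ by an edge with $p\ge1/(4d)$. Take $X=X_j$. Applying \eqref{eq:move} at most $j$ times, and its mirror image at most $j$ times, proves the stated inequality.

It remains to bound $|X_j|$. In the positive orthant, all $2d$ neighbors of an even vertex of $A_n$ belong to $A_n$. So the number of lattice edges leaving $X_i\cup N_i$ is exactly
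\[
D_i=2d\,(|N_i|-|X_i|).
\]
Every vertex of $X_i$ is matched into $N_i$, so the probabilities of these edges sum to $|N_i|-|X_i|$. Their average is therefore $1/(2d)$. It follows that at least $D_i/(4d)$ of them have $p\ge1/(4d)$. By the isoperimetric inequality in $\Z^d$,
\[
|X_{i+1}|-|X_i|\ge \frac{D_i}{8d^2}\ge c\,|X_i|^{(d-1)/d}.
\]
Hence $|X_j|\ge c(d)j^d$.
\end{proof}

\subsection{The weight of two monomers}

\begin{prop}\label{prop:pair}
Let $K\subset\Omega$ be compact and let $t_0,\eta>0$. For all large $n$, every even $x=(y,t)\in A_n$ that lies over $K$ and has $t\ge t_0n$ satisfies
\[
Z(x,\theta x)\le Z\,\exp(-2a_*t+\eta n).
\]
\end{prop}

\begin{proof}
It suffices to prove this with $C\eta$ in place of $\eta$, where $C=C(d)$. We may assume $Z(x,\theta x)>0$. Choose $\delta<\min(\eta,t_0/3)$ so that the closed $3\delta$-neighborhood $K'$ of $K$ lies in $\Omega$. Let $j=\lfloor\delta n\rfloor$, and take $X$ from Lemma~\ref{lem:harnack}.

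For $x_1\in X$ write $x_1^+=x_1+e_d$. Lemma~\ref{lem:switch}(b) gives $Z(x_1,\theta x_2)\,Z(\theta x_2^+,x_1^+)\le2Z^2$. Therefore
\begin{equation}\label{eq:G}
\frac{Z(x_1^+,\theta x_2^+)}Z\le G:=\frac{2\,(8d)^{2j}\,Z}{Z(x,\theta x)}\qquad\text{for all }x_1,x_2\in X .
\end{equation}
We bound $G$ from below by inserting many paths at once.

\emph{The paths.} For even $R$, the free walk hits the brick exactly $R$ below its starting point with probability at least polynomially small in $R$. So we can fix an even $R$ for which there are at least $e^{(a_*-\eta)R}$ paths from a brick to the brick $R$ below it.

Choose $Y\subset X$ whose horizontal positions are more than $2R$ apart. Each vertical line contains $O(j)$ points of $X$, so we can arrange that $N=|Y|\ge c_1n^{d-1}$. Here $c_1>0$ depends only on $d$, $\delta$ and $R$.

For $x_1\in Y$, let $D=\{x_1,x_1^+\}$, and let $t_1$ be the height of this brick. Join $D$ to $\theta D$ by $\lfloor t_1/R\rfloor$ of the paths above, then vertical steps, then $\lfloor t_1/R\rfloor$ more. The resulting path stays in $A_n$, since $|y|_1+|t|$ does not increase as one moves along it toward height zero. There are at least $e^{\mc S}$ choices, where
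\[
\mc S=2(a_*-\eta)(t-2j-R).
\]
Paths from different points of $Y$ are disjoint. Choose them independently and uniformly, and modify $\tau_0$ along them. This gives a random matching $\tau'$ of entropy at least $N\mc S$. Its uncovered vertices are the points $x_1^+$ and $\theta x_1^+$, for $x_1\in Y$.

\emph{Two bounds on a partition function.} Give these $2N$ vertices the weight $\lambda=G^{-1/2}$, and give all others weight zero. Iterating Lemma~\ref{lem:switch}(a) and using \eqref{eq:G},
\begin{equation}\label{eq:up}
Z_{A_n}(\lambda)\le Z\sum_{i=0}^N\binom Ni^2\,i!\le Z\,(1+N)^N .
\end{equation}

For a lower bound, apply Proposition~\ref{prop:lower} to $K'$ with a small parameter $\eta'$. In each block containing a vertex over $K'$, replace mass $1-\eta'$ at $\tau_0$ by the same mass of the law of $\tau'$. The new laws are compatible, because $\tau'$ agrees with $\tau_0$ on all edges meeting the other blocks. By concavity and subadditivity, the modified blocks have total entropy at least $(1-\eta')N\mc S$. Lemma~\ref{lem:glue} gives
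\begin{equation}\label{eq:down}
\log Z_{A_n}(\lambda)\ge\log Z-\eta'n^d+(1-\eta')\,N\,(\mc S-\log G).
\end{equation}

Take $\eta'\le\min(\frac12,c_1\eta/4)$. Comparing \eqref{eq:up} with \eqref{eq:down} gives $\log G\ge\mc S-\eta n$ for large $n$. Substituting the definitions of $G$ and $\mc S$ completes the proof.
\end{proof}

\subsection{Proof of the arctic theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K_0\subset\Omega$ be compact. We first show that, with probability at least $1-e^{-c'n}$, no defect path visits a brick of height $0$ or $1$ over $K_0$.

Fix such a brick $D$. Choose $\delta$ so that the closed $2\delta$-neighborhood of $K_0$ lies in $\Omega$. Over this neighborhood $A_n$ is a union of bricks, so a defect path cannot begin or end there.

Follow the path through $D$ upward and downward, until its horizontal $\ell^1$ distance from $D$ first reaches $\delta n$. This takes at most $2n$ steps in each direction. It ends at bricks $D_+$ and $D_-$ of heights $t_+$ and $-t_-$, where $t_\pm\ge\delta n-1$.

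Fix one possible segment from $D_+$ to $D_-$. Let $x$ be the even cube of $D_+$, and let $v$ be the odd cube of $D_-$. Restoring the bricks strictly between $D_+$ and $D_-$ is an injection from the tilings containing this segment into the tilings of $A_n\setminus\{x,v\}$. By Lemma~\ref{lem:switch}(c) and Proposition~\ref{prop:pair}, for any fixed $\eta>0$ and large $n$, the segment has probability at most
\[
Z(x,v)/Z\le\exp\big(-a_*(t_++t_-)+\eta n+O(1)\big).
\]
Now $e^{-a_*(t_++t_-)}$ is the probability that the free walk takes the steps of the segment. Summed over segments, it is at most the probability that the free walk moves horizontally by $\delta n$ within $2n$ steps. By Azuma's inequality this is at most $Ce^{-c\delta^2n}$. Take $\eta<c\delta^2/2$ and sum over the $O(n^{d-1})$ choices of $D$. This proves the claim.

Now let $c=c_0/4$. By symmetry we may assume that $K\subset F_d(c)$ lies in the component where all $y_j>0$. Put $\xi(y)=1-\sum y_j$, and let
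\[
K_1=\big\{y':\ |y'-y|_1\le\xi(y)\text{ for some }(y,t)\in K\big\}.
\]
For such $y'$ we have $\xi(y')\le2\xi(y)<2c\min y_j$ and $\min y_j'>(1-c)\min y_j$. So $K_1$ is a compact subset of $\Omega$. Let $K_0\subset\Omega$ be a compact neighborhood of $K_1$.

If a brick meeting $nK$ is not in $\tau$, then it lies on a defect path. Follow this path toward height zero. Each step changes the height by at least one and the horizontal position by at most one. Since $|t|\le\xi(y)$ on $K$, for large $n$ the path reaches height $0$ or $1$ over $K_0$. We have just shown that this is exponentially unlikely.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
The direction is constant on each frozen region. The reflections in the hyperplanes $x_i=\pm x_j$ preserve the uniform measure and exchange dominoes parallel to $e_i$ with dominoes parallel to $e_j$. So no point with $|x_i|=|x_j|$ is frozen with direction $\pm e_i$.

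Consider the frozen region containing the interior of a given component of $F_i(c)$. It must stay inside $\{|x_i|<\min_{j\ne i}|x_j|\}$. It therefore determines $i$ and the signs of the $x_j$ for $j\ne i$, and these determine the ridge.
\end{proof}

\section{Open problems}\label{sec:open}
\stepcounter{subsection}

\begin{problem}
Are there exactly $d\,2^{d-1}$ frozen regions? Is the arctic surface smooth?
\end{problem}

Our proof uses reflection symmetry twice: to make the potential vanish on the hyperplane through a ridge, and in Lemma~\ref{lem:switch}(c).

\begin{problem}
Suppose two facets of an arbitrary region meet at a ridge as they do in $A$. Under what conditions on the rest of the region does the tiling freeze there?
\end{problem}

\begin{problem}
Kenyon and Wolfram conjecture that the multinomial dimer model has frozen regions for every finite $N$ \cite{KW}. Can the method here be adapted to $N>1$? One would need a replacement for Lemma~\ref{lem:ent}(c).
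\end{problem}

\end{document}
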